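# Kauffman bracket skein modules detect essential spheres and tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Detcherry, Kalfagianni and Sikora conjectured that the skein module of a closed 3-manifold is finitely generated, or equivalently tame, exactly when the manifold is irreducible and non-Haken. They proved this for Seifert manifolds. We prove it for every closed non-hyperbolic 3-manifold. The same construction shows that the generic skein module of any oriented 3-manifold is nonzero. It also disproves the conjectured equality between the dimension of that module and the dimension of degree-zero Abouzaid–Manolescu homology.

## 1. Introduction

All 3-manifolds are oriented. Let $S(M;R)$ be the Kauffman bracket skein module, $\mathcal X(M)$ the $\mathrm{SL}_2(\mathbb C)$-character scheme, and $X(M)$ its set of points. A $\mathbb Q[A^{\pm1}]$-module is *tame* if it is a direct sum of cyclic modules and, for some odd $N$, does not contain $\mathbb Q[A^{\pm1}]/(\phi_{2N})$, where $\phi_{2N}$ is the cyclotomic polynomial.

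**Conjecture** [DKS2, Conjecture 1.1]. *For a closed 3-manifold $M$ the following are equivalent:*

- (a) *$M$ is irreducible and non-Haken;*
- (b) *$S(M;\mathbb Z[A^{\pm1}])$ is finitely generated;*
- (c) *$S(M;\mathbb Q[A^{\pm1}])$ is tame.*

### Previous results

The main theorem of [DKS2] proves the conjecture for Seifert manifolds.

The space $S(M;\mathbb Q(A))$ is finite-dimensional [GJS, BD2, JR], and tameness implies
$$|X(M)|\le \dim S(M;\mathbb Q(A))\le\dim\mathbb C[\mathcal X(M)] \tag{1}$$
by [DKS1, Theorem 1.1]. The conjecture therefore holds when $X(M)$ is infinite. By the gauge-theoretic results of [Z, GSZ], this covers connected sums with two prime summands different from $\mathbb{RP}^3$. The sums $\mathbb{RP}^3\#L(2p,1)$ are treated in [Mr, BD1]. For families of hyperbolic Dehn fillings see [DKS1, Ki].

These results leave open the general toroidal manifold with finite $X(M)$, such as Motegi's examples [Mo], and the general sum $\mathbb{RP}^3\#N$.

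### New results

Let $\overline S(M)$ be the image of $S(M;\mathbb Q[A^{\pm1}])$ in $S(M;\mathbb Q(A))$.

**Theorem A.** *Suppose a closed 3-manifold $M$ contains an essential sphere or an incompressible torus. Then $X(M)$ is infinite or $\overline S(M)$ is not finitely generated. In particular, $S(M;\mathbb Q[A^{\pm1}])$ is not tame. Consequently the conjecture holds for every closed non-hyperbolic 3-manifold.*

**Theorem B.** *For every 3-manifold $M$, the empty link is nonzero in $S(M;\mathbb Q(A))$.*

This proves [DKS1, Conjecture 1.6]. The case of rational homology spheres is [DKS1, Theorem 1.7].

**Theorem C.** *For each $m\geq1$ there is a graph manifold $M_m$ that is an integral homology sphere, has finite reduced character scheme, and satisfies*
$$|X(M_m)|=12m+7,\qquad \dim S(M_m;\mathbb Q(A))\ge 13m+6 .$$

For a homology sphere with finite reduced character scheme, the Abouzaid–Manolescu group $HP^0_\#(M)$ has dimension $|X(M)|$ [AM; DKS1, Remark 1.2]. So for $m\ge2$, Theorem C disproves the conjecture $\dim S(M;\mathbb Q(A))=\dim HP^0_\#(M)$ of [GJS, §6.3], in the form stated in [DKS1, DKS2]. It also shows that the upper bound in (1) can fail without tameness. It makes no claim about completed skein modules.

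We do not settle the conjecture of [DKS2] for hyperbolic manifolds.

### Method

We cut $M$ along tori and quantize a representation of each geometric piece. A spin structure makes the eigenvalues agree on the JSJ tori, but the cusp shapes disagree, so these representations do not glue. The same disagreement makes a formal Gaussian integral nondegenerate, and this integral gives a nonzero functional on the generic skein module. When there is a JSJ torus and $X(M)$ is finite, its values on links have poles of unbounded order at $A=-1$.

Formal wave functions and Gaussian gluing come from perturbative Chern–Simons theory [DGLZ]. Treating a Heegaard splitting as a quantized Lagrangian intersection follows [GJS].

## 2. Preliminaries

Put $\mathcal O=\mathbb C[[\hbar]]$, $\mathbb K=\mathbb C((\hbar))$ and $A=-e^{\hbar}$, so that $\mathbb Q(A)\subset\mathbb K$. Write $S(P)=S(P;\mathcal O)$. By [PS],
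$$S(P)/\hbar S(P)\cong\mathbb C[\mathcal X(P)],$$
with a knot corresponding to minus its trace. A character $\chi$ thus gives a map $\mathrm{ev}_\chi:S(P)\to\mathbb C$.

### 2.1. Tori

Let $T$ be a boundary torus of $P$. Define the quantum torus
$$\mathbb T=\bigoplus_{v\in H_1(T)}\mathcal O E_v,\qquad E_vE_w=e^{\hbar\omega(v,w)}E_{v+w},$$
where $\omega$ is the intersection form, with sign fixed by the boundary orientation. By [FG], after changing the signs of their basis, the skein algebra of $T$ is the subalgebra fixed by $E_v\mapsto E_{-v}$. The simple closed curve $v$ is $-(E_v+E_{-v})$. The two sides of an interior torus have opposite forms $\omega$.

A map out of $S(P)$ is *boundary-linear* if it is linear over the skein algebras of all boundary tori.

For primitive $v$ and $\varepsilon=\pm1$, put $U(v,\varepsilon)=\mathbb T/\mathbb T(E_v-\varepsilon)$. If $(v,c)$ is a basis of $H_1(T)$, the elements $E_{jc}1$, $j\in\mathbb Z$, form an $\mathcal O$-basis of this module.

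For a solid torus $V$ with meridian $m$ and longitude $\ell$, there is a boundary-linear map (compare [FG, BS])
$$S(V)\to U(m,1),\qquad \emptyset\mapsto(E_\ell-E_{-\ell})1. \tag{2}$$
To see this, extend linearly over $\mathcal O[\ell]$. The Chebyshev element $S_{j-1}(\ell)$ goes to $\pm(E_{j\ell}-E_{-j\ell})1$, and $m$ acts on both by $-A^{2j}-A^{-2j}$. This suffices, because $m$ and $\ell$ generate the skein algebra once $\hbar$ is inverted.

The next lemma is a form of the description of the skein category of the torus in [GJV]. We give a direct proof.

**Lemma 2.1.** *Let $M'$ be obtained by cutting $M$ along a union $\mathcal T$ of disjoint tori. Let $g$ be a linear map from $S(M';\mathbb K)$ to a $\mathbb K$-vector space. Assume $g$ is balanced: $g(v_+x)=g(v_-x)$ for the two copies $v_\pm$ of any curve on $\mathcal T$. Then $g$ factors through a linear map $f$ on $S(M;\mathbb K)$.*

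*Moreover, a link $L$ transverse to $\mathcal T$ can be modified in a thin collar of $\mathcal T$ to a $\mathbb K$-combination $L^\sharp$ of links in $M'$ such that $f(L\cup L')=g(L^\sharp\cup L')$ for every link $L'$ missing $L$ and the collar.*

*Proof.* Let $n\ge2$. Take the skein algebra of tangles in $T\times I$ with $n$ endpoints on each end, and divide by the ideal of composites through fewer points. We claim that the quotient is zero.

The torus braid group, with constant framing, maps to the units of the quotient. A half twist $\sigma$ maps to the scalar $A^{\pm1}$. Let $x_i$ drag the $i$th point around a horizontal circle, and let $y$ drag the first point around a vertical circle. The $x_i$ agree modulo the normal closure of $\sigma$, so their images are proportional. The commutator $[x_2,y]$ is conjugate to $\sigma^{\pm2}$, whereas the rigid translation $x_1\cdots x_n$ is central. Hence $A^{2n}=1$ in the quotient, which proves the claim.

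By induction, for even $n$ the identity tangle is a $\mathbb K$-combination of tangles missing the middle level. If $L$ meets every torus evenly, insert such an expression at each torus to obtain $L^\sharp$. Otherwise put $L^\sharp=0$. Define $f(L)=g(L^\sharp)$.

To compare two parallel levels transverse to $L$, insert expressions at both. In each term, the two ways of cutting differ by moving a closed skein in $T\times I$ across the cut. Since $g$ is balanced, $f(L)$ depends on neither the level nor the expression. At each time in an isotopy, some level is transverse to the link and remains so for nearby times. Thus $f$ is isotopy invariant. It respects skein relations because these can be moved off the collar. ∎

### 2.2. Marked links

A *marked link* with $b$ marks is a multilinear expression
$$L\cup(K_1-t_1)\cup\dots\cup(K_b-t_b),$$
where $L\cup K_1\cup\dots\cup K_b$ is a framed link, the $K_j$ are knots, and $t_j\in\mathbb C$.

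Given a character $\chi$, let $F^N\subset S(P)$ be the $\mathcal O$-span of the elements $\hbar^ax$, where $x$ has $b$ marks with $t_j=\mathrm{ev}_\chi(K_j)$ and $2a+b\ge N$.

**Lemma 2.2.**

1. *If $P=\Sigma\times I$ and $\mathfrak M=\ker \mathrm{ev}_\chi$, then $\mathfrak M^N\subset F^N$ and $F^{2N}\subset\mathfrak M^N$.*
2. *Suppose a marked link has $N$ marked components, all homotopic to a curve $v\subset\partial P$, and all $t_j=t$. Then it lies in $\sum_{2a+j\ge N}\hbar^a(v-t)^jS(P)$.*

*Proof.* A crossing change or framing change alters a marked link by $\hbar$ times a combination of marked links in which at most two marks have been lost. Use such changes to move $K_1$ above everything else in case 1, or to the boundary curve $v$ in case 2. This splits off the factor $K_1-t_1$. Induction on the number of marks gives assertion 2, and gives $F^N\subset\sum_{2a+j\ge N}\hbar^a\mathfrak M^j$ in case 1.

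Conversely, writing each component as $(K-\mathrm{ev}_\chi K)+\mathrm{ev}_\chi K$ shows that $\mathfrak M\subset F^1$. Also $F^iF^j\subset F^{i+j}$. ∎

### 2.3. Formal modules

Consider tori $T_1,\dots,T_n$ with bases $(\mu_i,\lambda_i)$ and homomorphisms $\xi_i:H_1(T_i)\to\mathbb C^*$. Put $\eta_i=\omega(\mu_i,\lambda_i)=\pm1$. In $\mathbb C[[\hbar,u_1,\dots,u_n]]$, give $u_i$ weight 1 and $\hbar$ weight 2. A *phase* with *shapes* $s_i\in\mathbb C$ is a series
$$\Phi=-\tfrac12\sum_i\eta_is_iu_i^2+(\text{terms of weight}\ge3).$$

Let $\mathcal M(\Phi)$ be this power series ring with the following action of the quantum tori:
$$p_i=-\eta_i(2\hbar\,\partial_{u_i}+\partial_{u_i}\Phi),\qquad E_v=\xi_i(v)\exp(au_i+bp_i)\quad(v=a\mu_i+b\lambda_i). \tag{3}$$
The exponentials converge because $u_i$ and $p_i$ raise weight. The relations hold because $[u_i,p_i]=2\eta_i\hbar$ and operators with different indices commute.

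For one torus, let $v=a\mu+b\lambda$ be primitive with $b\ne0$ and $\xi(v)=\varepsilon$. The quadratic phase of shape $-a/b$ satisfies $(au+bp)1=0$. It therefore gives a $\mathbb T$-linear map
$$U(v,\varepsilon)\to\mathcal M(\Phi),\qquad1\mapsto1. \tag{4}$$

## 3. Quantizing a parabolic representation

**Proposition 3.1.** *Let $P$ be compact and connected, with boundary consisting of $n\geq0$ tori. Let $\rho:\pi_1P\to\mathrm{SL}_2(\mathbb C)$ be irreducible, with character $\chi$. Suppose*
$$\rho(\mu_i)=\exp N_i,\qquad\rho(\lambda_i)=\xi_i(\lambda_i)\exp(s_iN_i),$$
*where $N_i\neq0$ is nilpotent, $\xi_i(\mu_i)=1$ and $\xi_i(\lambda_i)=\pm1$. Suppose also that the functions $\operatorname{tr}\mu_i-2$ generate the maximal ideal of the local ring of $\mathcal X(P)$ at $\chi$.*

*Then there are a phase $\Phi$ with shapes $s_i$ and a boundary-linear map $Z:S(P)\to\mathcal M(\Phi)$ with $Z(\emptyset)=1$. The constant term of $Z(x)$ is $\mathrm{ev}_\chi(x)$, and $Z$ is continuous for the filtration $F^N$ and the weight filtration.*

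*Proof.* Put $Q=\varprojlim S(P)/F^N$, and let $t_i$ be the boundary skein $-\mu_i-2$.

**Step 1: $Q$ is free over $\mathbb C[[\hbar,t_1,\dots,t_n]]$ on the empty link.**

Fill $P$ along the $\mu_i$. Choose a Heegaard surface, of genus $g$, containing the link of cores. Push half of each core to either side of it. This gives $P=H_1\cup_\Sigma H_2$, where the $H_j$ are handlebodies of genus $g+n$. The surface $\Sigma$ has two boundary curves $\partial_i,\partial_i'$ parallel to each $\mu_i$.

Each $H_j$ is obtained by attaching 2-handles and a 3-handle to one side of $\Sigma\times I$. Put $D=S(\Sigma\times I)$. The handle-sliding presentation [P1] gives
$$S(H_j)=D/J_j,\qquad S(P)=D/(J_1+J_2),$$
where $J_1$ is a left ideal and $J_2$ is a right ideal. The modules $D$ and $D/J_j$ are free over $\mathcal O$. The elements $t_i=-\partial_i-2$ and $w_i=\partial_i-\partial_i'$ are central in $D$, and $w_i\in J_1\cap J_2$.

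Put $d=3(g+n)-3$. At the irreducible character $\chi$, the scheme $\mathcal X(\Sigma)$ is smooth of dimension $2d$, with tangent space $H^1(\Sigma;\operatorname{Ad}\rho)$. Its subschemes $\mathcal X(H_j)$ are smooth of dimension $d$ there [S2].

By duality and irreducibility, $H^2(\Sigma,\partial\Sigma;\operatorname{Ad}\rho)=0$. So restriction to $H^1(\partial\Sigma;\operatorname{Ad}\rho)$ is onto. Since the boundary holonomies are noncentral, the $2n$ boundary traces have independent differentials. In particular the $dw_i$ are independent.

Choose $a_1,\dots,a_{d-n}\in J_1$ whose differentials complete the $dw_i$ to a basis of the conormal space of $\mathcal X(H_1)$. Choose $b_1,\dots,b_{d-n}\in J_2$ likewise. By hypothesis, the differentials of $t,w,b,a$ span the cotangent space of $\mathcal X(\Sigma)$. There are $2d$ of these functions, so they are local coordinates.

Now complete at $\mathfrak M=\ker\mathrm{ev}_\chi\subset D$. Let $N$ be $D$, $D/J_1$ or $D/J_2$, reading products on the right in the last case. The quotients $N/\mathfrak M^rN$ are finite-dimensional, so $\widehat N/\hbar\widehat N$ is the completion of $N/\hbar N$.

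The module $\widehat N$ has no $\hbar$-torsion. Indeed, $D/\hbar^{r+1}D$ is Noetherian, and in it $\mathfrak M$ has a centralizing sequence of generators beginning with $\hbar$. Such an ideal has the Artin–Rees property [MR, §4.2]. Hence, for some $r'$,
$$\mathfrak M^{r'}N\cap\hbar N\subset\hbar\mathfrak M^rN+\hbar^{r+1}N=\hbar\mathfrak M^rN .$$
Since $N$ is torsion-free, $\hbar x\in\mathfrak M^{r'}N$ implies $x\in\mathfrak M^rN$, as required.

Successive approximation in $\hbar$ now gives topological bases of ordered monomials:
$$\hbar^kt^\alpha w^\beta b^\gamma a^\delta\ \text{ for }\widehat D,\qquad \hbar^kt^\alpha b^\gamma\ \text{ for }\widehat D/\widehat J_1,\qquad \hbar^kt^\alpha a^\delta\ \text{ for }\widehat D/\widehat J_2 .$$
Here $\widehat J_j$ is the closure of $J_j$. The monomials with $(\beta,\delta)\ne0$ lie in $\widehat J_1$, so by the second basis they span it topologically. Likewise those with $(\beta,\gamma)\neq0$ span $\widehat J_2$. Therefore $\widehat D/(\widehat J_1+\widehat J_2)=\mathbb C[[\hbar,t]]$. By Lemma 2.2(1), this quotient is $Q$.

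**Step 2: the boundary action.**

The ideal $\ker \mathrm{ev}_\chi$ in the skein algebra of $T_i$ maps $F^N$ into $F^{N+1}$. So the completion of that algebra acts continuously on $Q$.

The formula for $E_v$ in (3) identifies this completion with the even part of the formal Weyl algebra on $u_i,p_i$. Indeed, it is an isomorphism modulo $\hbar$, both algebras are complete, and the Weyl algebra is torsion-free. Put $z_i=u_i^2$. Since $t_i=2\cosh u_i-2$, Step 1 identifies $Q$ with $\mathbb C[[\hbar,z_1,\dots,z_n]]$.

Put $q_i=-\eta_ip_i$ and $\theta_i=u_iq_i$. Then
$$[\theta_i,z_j]=4\hbar\delta_{ij}z_i,\qquad z_iq_i^2=\theta_i(\theta_i-2\hbar).$$
By the first relation, $\theta_i$ acts on $Q$ as $4\hbar z_i\partial_{z_i}+g_i$ for a series $g_i$. Applying the second to $1$ gives $g_i(g_i-2\hbar)\equiv0\pmod{z_i}$. Hence
$$g_i\equiv2\hbar\kappa_i\pmod{z_i},\qquad\kappa_i\in\{0,1\}.$$

The relations $[\theta_i,\theta_j]=0$ say that $z_i\partial_{z_i}g_j=z_j\partial_{z_j}g_i$. By the formal Poincaré lemma there is $\Phi\in\mathbb C[[\hbar,z]]$, vanishing at $z=0$, with
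$$g_i=2\hbar\kappa_i+u_i\partial_{u_i}\Phi .$$
For a representation $\rho'$ near $\rho$, write $\rho'(\mu_i)=\exp N_i'$. Then $\rho'(\lambda_i)=\xi_i(\lambda_i)\exp(s_i'N_i')$ with $s_i'$ near $s_i$. Thus modulo $\hbar$ the series $g_i$ is the function $-\eta_is_i'z_i$, and $\Phi$ is a phase with shapes $s_i$.

Write $u^\kappa=\prod u_i^{\kappa_i}$. Multiplication by $u^\kappa$ is a map $Q\to\mathcal M(\Phi)$ intertwining the $z_i$ and the $\theta_i$. It therefore intertwines $z_iq_i^2$, and hence $q_i^2$. These operators generate the even Weyl algebras topologically. We obtain a continuous boundary-linear map $Z:S(P)\to\mathcal M(\Phi)$ with
$$Z(\emptyset)=u^\kappa,\qquad Z(x)=u^\kappa\big(\mathrm{ev}_\chi(x)+\text{terms of positive weight}\big).$$

**Step 3: every $\kappa_i$ is zero.**

Suppose $\kappa_i=1$, and attach a solid torus with meridian $\mu_i$ to $T_i$. The pairing
$$\mathcal M(\Phi)\times U(\mu_i,1)\ni(\psi,E_v1)\longmapsto(E_v\psi)|_{u_i=0}$$
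is well defined and balanced. By (2) and Lemma 2.1, the series
$$\big((E_{\lambda_i}-E_{-\lambda_i})Z(x)\big)\big|_{u_i=0}$$
depends only on the image of $x$ in the skein module of the filled manifold. Its part of weight $|\kappa|+1$ is $\pm4\hbar\,\mathrm{ev}_\chi(x)\,u^\kappa/u_i$.

For any $\gamma\in\pi_1P$, there are knots representing $\gamma$ and $\gamma\mu_i$ that become isotopic after the filling. Hence $\operatorname{tr}\rho(\gamma\mu_i)=\operatorname{tr}\rho(\gamma)$ for all $\gamma$. Irreducibility forces $\rho(\mu_i)=I$, a contradiction. ∎

The proposition applies to any lift of the holonomy of a complete finite-volume hyperbolic manifold, with any primitive peripheral classes $\mu_i$ of trace 2. There $\dim H^1(P;\operatorname{Ad}\rho)=n$ and the traces of the $\mu_i$ are local coordinates, by Weil and Thurston; see [Ka, MP1].

## 4. The product of a pair of pants and a circle

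Let $P_0=\Sigma_{0,3}\times S^1$, with fiber $h$ and horizontal boundary curves $c_1,c_2,c_3$.

**Proposition 4.1.** *For each $\varepsilon=\pm1$ there is a boundary-linear map $S(P_0)\to U(h,\varepsilon)^{\otimes3}$ sending $\emptyset$ to $1\otimes1\otimes1$.*

*Proof.* Let $\rho(h)=\varepsilon I$. On $\Sigma_{0,3}$, let $\rho$ be the irreducible representation with all $\rho(c_i)$ parabolic of trace $-2$. Put $\mu_i=rc_i+h$ and $\lambda_i=c_i$, where $r=1$ if $\varepsilon=-1$ and $r=2$ if $\varepsilon=1$.

By Künneth, $H^1(P_0;\operatorname{Ad}\rho)=H^1(\Sigma_{0,3};\operatorname{Ad}\rho)$. So the traces of the $c_i$, and hence those of the $\mu_i$, are local coordinates. Proposition 3.1 gives $Z:S(P_0)\to\mathcal M(\Phi)$, with shapes $1/r$. We identify its image using a version of a relation from [DKS2, §4].

Work in the skein algebra of tangles in $\Sigma_{0,3}\times I$ with one endpoint on each end. The $c_i$ are central. Bring the strand near the $i$th boundary annulus and resolve its crossing with $c_i$. This gives
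$$c_i=Aa_i+A^{-1}a_i^{-1},$$
where $a_i$ is a framed braid taking the strand around the $i$th hole. With suitable numbering, $a_1a_2a_3$ is a trivial strand with twisted framing, and hence a scalar.

To compute the scalar, cap the first two holes. Each $a_i$ becomes a power of $-A^3$. Also $c_1,c_2$ become $-A^2-A^{-2}$, and $c_3$ becomes $-A^4-A^{-4}$. This forces $a_1,a_2\mapsto-A^{-3}$ and $a_3\mapsto-A^3$. Hence the elements $b_i=Aa_i$ satisfy
$$b_i+b_i^{-1}=c_i,\qquad b_1b_2b_3=-1 .$$
Writing $\delta_i=b_i-b_i^{-1}$, we get
$$\delta_3=b_1b_2-b_2^{-1}b_1^{-1}=\tfrac12(c_2\delta_1+c_1\delta_2)+\tfrac14[\delta_1,\delta_2].$$

Closing tangles in $P_0$ kills commutators. The closures $d_i$ of the $\delta_i$ therefore satisfy $2d_3=c_2d_1+c_1d_2$ and its cyclic permutations. This system has determinant
$$8-2(c_1^2+c_2^2+c_3^2)-2c_1c_2c_3.$$
On $\mathcal M(\Phi)$ the determinant acts as $-32$ plus an operator raising weight, so it is invertible. Thus $Z(d_i)=0$.

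The element $d_i$ is the difference of the two terms in the resolution of $c_i\cdot h$, so
$$d_i=\pm(E_{c_i}-E_{-c_i})(E_h-E_{-h})\,\emptyset .$$
The first factor is injective on $\mathcal M(\Phi)$, because modulo $\hbar$ it is multiplication by a nonzero series. The second is $2\varepsilon\sinh(u_i-rp_i)$, which is an invertible operator times $u_i-rp_i$. Hence $(u_i-rp_i)1=0$, and $E_h1=\varepsilon1$ on each torus.

This gives a map $U(h,\varepsilon)^{\otimes3}\to\mathcal M(\Phi)$. It is injective, since modulo $\hbar$ it sends the standard basis to the independent series $\pm\exp(\sum j_iu_i/r)$. Finally, $S(P_0)$ is generated by $\emptyset$ over its boundary algebras [MD; DKS2, §4.3]. So $Z$ factors through this submodule. ∎

## 5. A functional on the skein module

A *block decomposition* of a closed manifold is a decomposition along finitely many disjoint tori, possibly none, into:

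- compact cores of finite-volume hyperbolic manifolds;
- copies of $P_0$;
- solid tori, each glued to a copy of $P_0$ whose fiber has intersection number at least 2 with the meridian.

A cutting torus is *matched* if both sides are copies of $P_0$ with the same fiber. Otherwise it is *transverse*.

**Lemma 5.1.** *Every closed irreducible 3-manifold other than $S^3$, a lens space or a torus bundle has a block decomposition.*

*Proof.* By geometrization, it suffices to decompose a Seifert piece $N$ that is neither a solid torus nor $T^2\times I$. Let $W$ be the orientable twisted $I$-bundle over the Klein bottle. It fibers over a disk with two singular fibers of order 2, so it is a union of blocks.

Remove from $N$ neighborhoods of the singular fibers. Also remove the copies of $W$ lying over enough disjoint Möbius bands to make the remaining base orientable. If that base has negative Euler characteristic, cut it into pairs of pants.

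Otherwise $N$ is a torus bundle, or $W$, or a union of two pieces each of which is $W$ or a solid torus. A filling of $W$ is a lens space, is reducible, or has meridian meeting the above fiber at least twice. So each case is either excluded or a union of blocks. ∎

A *datum* consists of a lift $\rho_P$ of the orientation-preserving holonomy of each hyperbolic block, a sign $\varepsilon_P$ for each copy of $P_0$, and a homomorphism $\xi_T:H_1(T)\to\mathbb C^*$ for each transverse torus. The signs must agree across matched tori. On each side of a transverse torus we require:

- $\operatorname{tr}\rho_P=2\xi_T$ on $H_1(T)$, for a hyperbolic block;
- $\xi_T(h)=\varepsilon_P$, for a copy of $P_0$;
- $\xi_T(m)=1$ and $\xi_T(\ell)\ne\pm1$, for a solid torus.

**Lemma 5.2.** *Every block decomposition has a datum in which $\xi_T$ takes values in $\{\pm1\}$ unless $T$ bounds a solid torus block.*

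*Proof.* Choose a spin structure on $M$, viewed as a double cover of the frame bundle. Pull it back to each cutting torus by a translation-invariant frame of the collar. Its monodromy is a homomorphism $\sigma_T:H_1(T)\to\{\pm1\}$.

The frame bundle of a hyperbolic block is $\Gamma\backslash\mathrm{PSL}_2(\mathbb C)$, so the spin structure defines a lift $\rho_P$ of $\Gamma$; compare [MP2]. A peripheral loop of translation-invariant frames follows a one-parameter unipotent subgroup. It lifts to a closed loop exactly when the corresponding trace is $+2$. Thus $\operatorname{tr}\rho_P=2\sigma_T$.

For a copy of $P_0$, the loops of frames along the three boundary fibers are homotopic. Put $\varepsilon_P=\sigma_T(h)$. Put $\xi_T=\sigma_T$ unless $T$ bounds a solid torus block.

In the remaining case, let $r\ge2$ be the intersection number of $h$ and $m$. We need $\zeta=\xi_T(\ell)\ne\pm1$ with $\zeta^r=\varepsilon_P$. Such a $\zeta$ exists if $r\ge3$. If $r=2$, then $h\equiv m\pmod2$. Along $m$ our frame makes one full turn relative to a frame extending over the meridian disk. Hence $\varepsilon_P=\sigma_T(m)=-1$, and $\zeta=i$ works. ∎

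Given a datum, a *test knot* $K$ with *value* $t$ is either of the following:

- a knot in a hyperbolic block $P$, with $t=-\operatorname{tr}\rho_P(K)$;
- a push-off of a curve $v$ on a transverse torus, with $t=-\xi_T(v)-\xi_T(v)^{-1}$.

Powers of $K$ denote parallel copies.

**Proposition 5.3.** *Every datum gives a linear map $f:S(M;\mathbb K)\to\mathbb K$ with these properties:*

1. *$f(\emptyset)=1$, and $f(L)\in\mathcal O$ if $L$ misses the cutting tori.*
2. *$f(K^N)\equiv t^N\pmod\hbar$ for a test knot $K$ with value $t$.*
3. *For such $K$ and any link $L$ disjoint from it, $f(L\cup(K-t)^N)\to0$ $\hbar$-adically as $N\to\infty$.*

*Proof.* On each transverse torus choose a basis $(\mu,\lambda)$, used on both sides, such that $\mu$ is not an adjacent fiber or meridian. If a side is hyperbolic, also require $\xi_T(\mu)=1$. This is possible because $\xi_T$ then takes values in $\{\pm1\}$.

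Apply Proposition 3.1, Proposition 4.1 or (2) to each block. At a matched torus, contract the two factors $U(h,\varepsilon)$ by
$$E_{ic}1\otimes E_{jc}1\longmapsto\delta_{i+j,0}.$$
This pairing is balanced, as one checks on $E_c$ and $E_h$. Apply (4) to every remaining factor $U$.

Each transverse torus now has two variables $u_T^\pm$ and two shapes $s_T^\pm$, where the superscript is the sign of $\eta$. The two shapes differ, for the following reasons. Shapes coming from (4) are real, and they differ for different slopes. Hyperbolic cusp shapes are nonreal. Two hyperbolic sides induce opposite orientations on $T$, so their shapes lie in opposite half-planes.

Multiply all the series and set $u_T^+=u_T^-=u_T$. The sum of the phases becomes
$$\Psi=\tfrac12\sum_T\tau_Tu_T^2+\Psi',\qquad\tau_T=s_T^--s_T^+\ne0,$$
where $\Psi'$ has weight at least 3. Define the formal Gaussian integral
$$I(\varphi)=\exp\Big(-\hbar\sum_T\tau_T^{-1}\partial_{u_T}^2\Big)\big(\varphi\, e^{\Psi'/2\hbar}\big)\Big|_{u=0}.$$

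The series $\Psi'/\hbar$ has positive weight, and the differential operator preserves weight. So $I$ is well defined with values in $\mathcal O$. It sends series of weight at least $2N$ into $\hbar^N\mathcal O$. Modulo $\hbar$, it takes the constant term.

The identity $[\exp(-\hbar\tau^{-1}\partial_u^2),u]=-2\hbar\tau^{-1}\partial_u\exp(-\hbar\tau^{-1}\partial_u^2)$ gives integration by parts:
$$I\big((2\hbar\,\partial_{u_T}+\partial_{u_T}\Psi)\varphi\big)=0 .$$
By the chain rule, this says that $p_T^+$ and $p_T^-$ have the same effect under $I$. So do $u_T^+$ and $u_T^-$, and therefore so do the two copies of each $E_v$.

We have constructed a balanced $\mathcal O$-valued map $g$ on the tensor product of the skein modules of the blocks, with $g(\emptyset)\equiv1\pmod\hbar$. Divide by $g(\emptyset)$ and apply Lemma 2.1 to obtain $f$. Properties 1 and 2 follow from the construction.

For property 3, write $L^\sharp=\sum r_jL_j$, with coefficients $r_j\in\mathbb K$ independent of $N$. It suffices to show that $g(L_j\cup(K-t)^N)\to0$. In a hyperbolic block, this is the continuity in Proposition 3.1. For a push-off of $v$, it follows from Lemma 2.2(2), because $v-t$ raises weight. ∎

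### Proof of Theorem B

A relation $\emptyset=0$ would already hold in a compact submanifold, and such a submanifold embeds in a closed one. So assume $M$ is closed. By [P2], disjoint union induces an isomorphism
$$S(M_1;\mathbb Q(A))\otimes S(M_2;\mathbb Q(A))\cong S(M_1\#M_2;\mathbb Q(A)). \tag{5}$$
We may therefore assume $M$ is prime. The statement is known for $S^3$, lens spaces and $S^1\times S^2$ [HP1, HP2]. By Lemmas 5.1 and 5.2 and Proposition 5.3, only torus bundles remain.

Let $\varphi\in\mathrm{SL}_2(\mathbb Z)$ be the monodromy. The formula $v\cdot x=E_vxE_{-\varphi v}$ defines an action of $\mathbb Z^2$ on $\mathbb T\otimes\mathbb K$ that permutes the lines $\mathbb KE_w$. The stabilizer of $\mathbb KE_0$ is $\ker(\varphi-1)$, and it fixes $E_0$. So there is an invariant functional $g$ with $g(E_0)=1$. It satisfies $g(E_vx)=g(xE_{\varphi v})$, and Lemma 2.1 applies to its restriction to the skein algebra. ∎

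## 6. Proof of Theorem A

**Proposition 6.1.** *Let $M$ be closed and irreducible, and neither hyperbolic nor Seifert fibered. If $X(M)$ is finite, then $\overline S(M)$ is not finitely generated.*

*Proof.* Finiteness of $X(M)$ gives $b_1(M)=0$. So $M$ has a block decomposition, and its dual graph is a tree. Some transverse torus $T$ does not bound a solid torus block. Otherwise $M$ would be a single hyperbolic block, or the fibrations would fit together to make $M$ Seifert fibered.

Take the datum of Lemma 5.2 and its functional $f$. Write $M=W_1\cup_TW_2$. Each $W_i$ contains a leaf of the tree, which is a hyperbolic block or a solid torus. Thus $W_i$ contains a test knot $K_i$ with value different from $\pm2$. Push-offs of a basis of $H_1(T)$ give test knots $K_3,K_4$ with values $\pm2$. Let $t_i$ be the value of $K_i$.

Suppose $\overline S(M)$ is finitely generated. Then there is a least integer $e$ with $\hbar^ef(S(M))\subset\mathcal O$. Reducing $\hbar^ef$ modulo $\hbar$ gives a nonzero functional $\bar f$ on the finite-dimensional algebra $R=\mathbb C[\mathcal X(M)]$.

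Apply Proposition 5.3(3) to finitely many links spanning $R$. It follows that $\bar f$ vanishes on $(K_i-t_i)^NR$ for large $N$ and $i=1,\dots,4$. These four ideals therefore do not generate $R$, so they have a common zero $\chi\in X(M)$. This character takes only the values $\pm2$ on $\pi_1T$. It also satisfies $\chi(\gamma_i)\ne\pm2$ for some $\gamma_i\in\pi_1W_i$, $i=1,2$.

We now bend along $T$. Choose a representation $\rho$ with character $\chi$, diagonal if $\chi$ is reducible. There are two cases.

- If $\rho(\pi_1T)$ is central, conjugate $\rho|_{\pi_1W_2}$ so that $\rho(\gamma_2)$ is not upper triangular.
- Otherwise $\rho$ is irreducible. Conjugate it so that $\rho(\pi_1T)$ is upper unipotent up to sign. One side, say $W_2$, then has an element whose image is not upper triangular.

In both cases $n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}$ centralizes $\rho(\pi_1T)$, and for some $\gamma\in\pi_1W_2$ the lower left entry $c'$ of $\rho(\gamma)$ is nonzero. Conjugating $\rho|_{\pi_1W_2}$ by $n_x$ gives a representation $\rho_x$ of $\pi_1M$.

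Write $\rho(\gamma_1)=\begin{pmatrix}a&b\\c&d\end{pmatrix}$. If $c\neq0$, the polynomial $\operatorname{tr}\rho_x(\gamma_1\gamma)$ has quadratic coefficient $-cc'\neq0$. If $c=0$, it has linear coefficient $(a-d)c'$, which is nonzero because $\chi(\gamma_1)\ne\pm2$. So $X(M)$ is infinite, a contradiction. ∎

**Proposition 6.2.** *If $M_1,M_2$ are closed and $\dim S(M_i;\mathbb Q(A))\ge2$ for $i=1,2$, then $\overline S(M_1\#M_2)$ is not finitely generated.*

*Proof.* Suppose it is. Put $\Lambda=\overline S(M_1\#M_2)\otimes_{\mathbb Q}\mathbb C$ and $\Lambda_i=\overline S(M_i)\otimes_{\mathbb Q}\mathbb C$. By (5) and Theorem B, each $\Lambda_i$ embeds in $\Lambda$. So $\Lambda_i$ is free over $\mathbb C[A^{\pm1}]$, of finite rank at least 2.

The modules $\Lambda_1\otimes\Lambda_2\subset\Lambda$ have equal rank. They therefore agree after localization at $A=\zeta$ for all but finitely many $\zeta$. Choose such a $\zeta$ that is a primitive $4r$th root of unity, with $r\geq3$. The Jones–Wenzl idempotent on $r-1$ strands is defined over this local ring. Its closure $\Delta=\pm(A^{2r}-A^{-2r})/(A^2-A^{-2})$ vanishes at $\zeta$.

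By [S1], the skein module at $\zeta$ modulo the diagrams containing this idempotent depends only on the boundary of the manifold. For $M_i$ this quotient therefore has dimension at most one. But $\Lambda_i/(A-\zeta)\Lambda_i$ is a quotient of the skein module at $\zeta$, and it has dimension at least two. So some diagram $D_i$ containing the idempotent is nonzero in $\Lambda_i/(A-\zeta)\Lambda_i$.

Form the connected sum $D$ of $D_1$ and $D_2$ along their edges colored $r-1$. It crosses the separating sphere in two such edges. Fuse these edges. Over $\mathbb C(A)$, a diagram meeting a sphere in a single edge of nonzero color vanishes. Hence, under (5),
$$D=\Delta^{-1}D_1\otimes D_2 .$$
This element lies in the localization of $\Lambda$ but not in that of $\Lambda_1\otimes\Lambda_2$, a contradiction. ∎

*Proof of Theorem A.* Consider the condition

> (F) $X(M)$ is finite and $\overline S(M)$ is finitely generated.

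Tameness implies (F), by (1) and the finite-dimensionality of $S(M;\mathbb Q(A))$.

Let $M$ be prime and satisfy (F). Then $M\neq S^1\times S^2$, so $M$ is irreducible. A Haken Seifert manifold has infinite $X(M)$ [DKS2, Theorem 1.3]. By Proposition 6.1, $M$ is therefore hyperbolic or a non-Haken Seifert manifold. In particular it contains no incompressible torus.

If moreover $M\ne S^3$, then $\dim S(M;\mathbb Q(A))\ge2$:

- If $M$ is hyperbolic, apply Proposition 3.1 to a lifted holonomy and to its complex conjugate. Their characters differ, so the two functionals are independent.
- If $M$ is Seifert fibered, its skein module is tame by [DKS2], so (1) applies. Also $|X(M)|\ge2$, since either $H_1(M)\neq0$ or $M$ is a Brieskorn sphere, which has an irreducible character.

If a nontrivial connected sum satisfied (F), so would each prime summand. Indeed, characters of a summand extend to the sum, and $\overline S$ of a summand embeds by (5) and Theorem B. Each summand would then have dimension at least 2, contradicting (5) and Proposition 6.2.

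Thus (F) excludes essential spheres and incompressible tori. For non-hyperbolic $M$, it forces $M$ to be an irreducible non-Haken Seifert manifold, which proves (c)⇒(a). A non-hyperbolic manifold satisfying (a) is Seifert fibered by geometrization, so (a)⇒(b) is the theorem of [DKS2]. The implication (b)⇒(c) is immediate. ∎

## 7. Proof of Theorem C

Let $Y$ be the trefoil exterior, with meridian $\mu$, longitude $\lambda$ and fiber $h=6\mu+\lambda$. Let $Y'$ be the exterior of the $(2,2m+1)$ torus knot, with fiber $h'=(4m+2)\mu'+\lambda'$. Define $M_m=Y\cup_TY'$ by
$$\mu'=\lambda,\qquad\lambda'=\mu-(4m+2)\lambda .$$
This is a homology sphere. The gluing sends $h'$ to $\mu$, a device borrowed from [Mo]. In particular $(h,h')$ is a basis of $H_1(T)$.

**Characters.** Suppose a representation is nonabelian on $Y'$. It sends the central element $h'=\mu$ to $\pm I$, so it is central on $Y$. It then kills $\lambda=\mu'$, and so is trivial on $Y'$, a contradiction.

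Hence every representation is abelian on $Y'$ and factors through the fundamental group of the filling
$$Y(\lambda')=\pm\Sigma(2,3,c),\qquad c=24m+13 .$$
This Brieskorn sphere has reduced character scheme, with the trivial character and $(c-1)/2=12m+6$ irreducible characters [DKS2, Theorem 1.5]. Thus $|X(M_m)|=12m+7$.

**Reducedness.** The trivial character is a reduced point because $H^1(M_m;\mathbb C)=0$. Let $\rho$ be irreducible. Since $h\equiv c\mu'\pmod{\lambda'}$, we have $\rho(\mu')^c=\pm I$. So $\rho(\mu')$ is diagonalizable, with eigenvalues $\theta^{\pm1}$ such that $\theta^2$ has odd order.

The roots of the Alexander polynomial $(x^{2m+1}+1)/(x+1)$ of $Y'$ have even order. Therefore $H^1(Y';\mathbb C_{\theta^{\pm2}})=0$ unless $\theta^2=1$. In either case, every $\operatorname{Ad}\rho$-cocycle vanishes on the commutator subgroup of $\pi_1Y'$. Cocycles on $\pi_1M_m$ thus descend to the Brieskorn sphere. It follows that $H^1(M_m;\operatorname{Ad}\rho)=0$, so $\mathcal X(M_m)$ is reduced.

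**Functionals.** For each of the $12m+6$ irreducible characters $\chi$, Proposition 3.1 with $n=0$ gives $f_\chi:S(M_m)\to\mathcal O$ reducing to $\mathrm{ev}_\chi$.

Each of $Y$ and $Y'$ is a copy of $P_0$ with two solid tori attached. Take both signs $\varepsilon_P=-1$, and put $\xi_T(h)=\xi_T(h')=-1$. Put $\xi(\ell)=i$ on the two solid tori of order 2, and $\xi(\ell)=e^{\pi i/3}$ on the solid torus of order 3 in $Y$. On the remaining solid torus, of order $2m+1$, put
$$\xi(\ell)=\zeta_j=e^{\pi i(2j-1)/(2m+1)},\qquad 1\le j\le m .$$
These $m$ data give functionals $f_1,\dots,f_m$ by Proposition 5.3.

**Independence.** Suppose
$$\sum_j\alpha_jf_j+\sum_\chi\beta_\chi f_\chi=0,$$
with coefficients in $\mathcal O$ not all divisible by $\hbar$. Let $K$ be the test knot given by $\ell$ in the last solid torus. Its values $-\zeta_j-\zeta_j^{-1}$ for the $m$ data are distinct.

In $Y'$ the knot $K$ is homologous to $\pm2\mu'$, so $\mathrm{ev}_\chi(K)=-\theta^2-\theta^{-2}$. This differs from all those values, because $\theta^2$ has odd order and each $\zeta_j$ has even order. Evaluating the relation on all powers of $K$ and reducing modulo $\hbar$ gives $\alpha_j\equiv0$ for every $j$.

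Next evaluate on links in the block $P_0\subset Y$. The $f_j$ take values in $\mathcal O$ there, so $\sum\beta_\chi\mathrm{ev}_\chi\equiv0$ on these links. The fundamental group of this block surjects onto that of the Brieskorn sphere. Hence the $\chi$ restrict to distinct characters of the block, and $\beta_\chi\equiv0$ for every $\chi$. This is a contradiction.

We have found $13m+6$ independent functionals on $S(M_m;\mathbb K)=S(M_m;\mathbb Q(A))\otimes\mathbb K$. ∎
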